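\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{assumption}[equation]{Assumption}

\def\CC{\mathbb{C}}
\def\DD{\mathbb{D}}
\def\KK{\mathbb{K}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\bT{\mathbf{T}}
\def\fm{\mathfrak{m}}
\DeclareMathOperator{\Fuk}{Fuk}
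\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Homological mirror symmetry for toric degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Gross--Siebert mirror pair consists of the general fibers of two toric degenerations with Legendre dual combinatorial data. We prove homological mirror symmetry in this setting, when the base is a spin rational homology sphere of dimension at least three, the singularities are simple, and the monodromy simplices are standard. The Fukaya category of the compact Calabi--Yau manifold is equivalent to the category of coherent sheaves on the generic fiber of a dual degeneration. In dimension three, this covers every simple polarized affine rational homology sphere.

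We construct the dual degeneration from the Floer cohomology of the positive real locus and its images under monodromy. Its structure is deduced from the concavity of the valuations defined by Lagrangian torus fibers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In its original form, Kontsevich's conjecture \cite{Kon} asks for an equivalence
$$\Fuk(X)\cong\Coh(Y)$$
for each mirror pair of compact Calabi--Yau manifolds.

Such pairs should be dual torus fibrations over an affine manifold with singularities \cite{SYZ, KS}, and Gross and Siebert turned this picture into a construction \cite{GS1,GS2,GS3}. Its input is a manifold $\Phi$ glued from lattice polytopes, with a fan at each vertex and a multivalued convex function $H$. The toric varieties of the polytopes glue to a scheme $X_0$, and the toric varieties of the fans glue to a scheme $Y_0=\bT(\Phi)$. The mirror pair is obtained by smoothing both. The construction contains that of Batyrev and Borisov \cite{Gross}, but it involves no ambient toric variety.

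Gammage and Shende \cite{GaSh} proved mirror symmetry for the singular space $\bT(\Phi)$, with a Weinstein manifold on the other side. They ended with the problem of passing to the smooth compact fibers of toric degenerations. That problem is the subject of this article.

\begin{theorem}\label{thm: main}
Let $(\Phi,H)$ be a polarized affine manifold of dimension $n\ge 3$ which is a spin rational homology sphere. Let $X$ be a smooth fiber of a positive toric degeneration of type $(\Phi,H)$, with the Fubini--Study form. There is a projective toric degeneration $\cY\to\Spec\CC[[t]]$, with central fiber $\bT(\Phi)$ and dual intersection complex $\Phi$, whose base change $Y$ to the Novikov field has the following properties.
\begin{enumerate}
\item There is a fully faithful functor $\Perf(Y)\to\Fuk(X)$.
\item If $\Phi$ is simple and its monodromy simplices are standard, then $Y$ is a smooth Calabi--Yau variety and this functor is an equivalence $\Coh(Y)\cong\Fuk(X)$.
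\end{enumerate}
\end{theorem}

The terms are defined in Section \ref{sec: affine}. Positivity is a condition on the real structure, satisfied by the degenerations which Gross and Siebert construct from trivial gluing data. Standardness of the monodromy simplices is their condition for the local models of the mirror to have smooth general fiber. In dimension three, standardness and the spin condition are automatic.

Equivalences for compact Calabi--Yau manifolds were previously known for hypersurfaces in projective space \cite{Seidel,Sheridan}, Greene--Plesser mirrors \cite{SS}, many Batyrev hypersurfaces \cite{GHHPS}, and K3 surfaces \cite{HK}. These proofs deform mirror symmetry for a divisor complement, which is also the strategy proposed in \cite{GaSh}. The work closest to ours is that of Bai and Haney \cite{BH}, who develop a proposal of Perutz and Siebert. For real toric degenerations admitting a suitable resolution, they embed in the Fukaya category the perfect complexes on a scheme defined by fixed point Floer cohomology. Outside the cases covered by \cite{GHHPS}, they leave open whether this scheme is smooth, whether it is the expected mirror, and whether the embedding is an equivalence.

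We use the same Lagrangians as they do: the positive real locus $L_0$ and its images $L_k$ under monodromy. We study them by family Floer theory \cite{Fukaya-cyclic,Tu,Abouzaid,Yuan}. The manifold $X$ has a smooth torus fibration over the interiors of the maximal cells of $\Phi$ and over neighborhoods of the vertices. Each fiber gives a valuation on $HF(L_i,L_j)$, and the valuation of a fixed class is a \emph{concave} function on each maximal cell. Concavity bounds the dimension of $HF(L_i,L_j)$ from above by a count of lattice points. A count of intersection points shows that the bound is attained, and this equality forces the Floer algebra to be the coordinate ring of a toric degeneration. In particular, we need neither a model for the singular fibers nor a count of the disks which they emit.

In Section \ref{sec: B} we carry out the algebraic part of this argument. We also show there that an arbitrary toric degeneration satisfying the hypothesis of (2) has smooth generic fiber. In Section \ref{sec: A} we construct the Lagrangians and the valuations. We prove the mirror theorem in Section \ref{sec: hms}, and in Section \ref{sec: existence} we check that it applies to the degenerations of Gross and Siebert. We do not compute the mirror map; see Section \ref{sec: epilogue}.

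\vspace{2mm}
{\bf Categorical conventions.} We write $\Lambda$ for the Novikov field over $\CC$ with variable $T$, and $\Lambda_+$ for its elements of positive valuation. We embed $\KK=\CC((t))$ in $\Lambda$ by $t\mapsto T$. By $\Coh$ we mean the bounded derived dg category, and by $\Fuk$ the split-closed, pretriangulated, $\ZZ$-graded Fukaya category. We take the foundations of the latter from the literature, and list the properties we use in Section \ref{sec: floer}.

\section{Affine manifolds and fanifolds}\label{sec: affine}

We begin by recalling the combinatorial data of \cite{GS1,GS3}.

\begin{definition}
A \emph{polarized affine manifold} $(\Phi,H)$ is a closed connected $n$-manifold $\Phi$ with the following data.
\begin{itemize}
\item A decomposition into lattice polytopes, called cells, any two of which are disjoint or meet in a common face.
\item For each vertex $w$, an embedding $\mu_w$ of its star into $\RR^n$ which sends $w$ to $0$ and is an integral affine isomorphism on each maximal cell. The tangent cones of the cells form a complete fan $\Sigma_w$.
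\item For each vertex $w$, a strictly convex integral piecewise linear function $H_w$ on $\Sigma_w$, given up to linear functions.
\end{itemize}
For each cell $F$, the quotient fan $\Sigma_F=\Sigma_w/F$ and the function which $H_w$ induces on it (up to linear functions) are required to be independent of the vertex $w\in F$.
\end{definition}

\begin{assumption}
Throughout, $n\geq 3$ and $\Phi$ is a rational homology sphere with $w_2(\Phi)=0$.
\end{assumption}

We write $\Delta$ for a maximal cell and $\Delta^\circ$ for its interior. Fix small disjoint balls $U_w$ around the vertices, and put
$$\Phi^\circ=\bigcup_\Delta\Delta^\circ\cup\bigcup_w U_w.$$
This is a connected integral affine manifold. An affine function is \emph{integral} if its slope and its values at lattice points are integral. A \emph{branch} of $kH$ is a function locally of the form $kH_w+a$, with $a$ integral affine. On $\Delta^\circ$, the branches are just the integral affine functions.

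The fans $\Sigma_F$ are the combinatorial data of a fanifold in the sense of \cite{GaSh}. As there, we write $Y_0=\bT(\Phi)$ for the scheme glued from their toric varieties $Y_F$. It is reduced and Gorenstein, with trivial dualizing sheaf, and $H^i(Y_0,\cO)=H^i(\Phi;\CC)$ \cite[Section 2.2]{GS1}.

The polarization defines an ample line bundle $\cO(1)$ on $Y_0$. A basis of $\Gamma(Y_w,\cO(k))$ is given by monomials $z^p$, where $p$ runs over the branches of $kH$ at $w$ with $p\ge0$ and $p(w)=0$. Restriction to $Y_F$ retains those $p$ which vanish along $F$. For $k>0$, the zero set of each $p$ is a cone of $\Sigma_w$. The $p$ which vanish exactly along $F$ are functions on $\Sigma_F$, so they form a set $B_k(F)$ independent of $w\in F$. Thus $\Gamma(Y_0,\cO(k))$ has a basis indexed by
$$B_k=\coprod_F B_k(F).$$

Now we turn to the other side. After a dilation, which only rescales the symplectic form, we may assume that all cells are normal polytopes. Let $\PP$ be the projective space with coordinates $\theta_m$ indexed by the lattice points of $\Phi$, and normalize $\omega_{FS}$ so that lines have area one. Each cell $F$ gives a toric variety $X_F\subset\PP$, embedded by its monomials, with open orbit $O_F$. Put $X_0=\bigcup X_F$, and
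$$\lambda_m=|\theta_m|^2\Big/\sum_{m'}|\theta_{m'}|^2.$$
The moment maps $\sum\lambda_m m$ identify the nonnegative real locus of $X_0$ with $\Phi$.

\begin{definition}\label{def: positive}
A \emph{positive toric degeneration} of type $(\Phi,H)$ is a flat family $\cX\subset\PP\times\DD$ over a disk with coordinate $\tau$, invariant under complex conjugation, with central fiber $X_0$, smooth fibers $X_\tau$ for $\tau\neq0$, and trivial relative dualizing sheaf. We require the following charts.
\begin{itemize}
\item Near each point $x\in\Phi\cap O_F$, the space $\cX$ is the product of $O_F$ with a neighborhood of the fixed point of an affine toric variety, and $\tau$ is a monomial cutting out the toric boundary. The chart commutes with conjugation and carries $\Phi$ to the nonnegative part of the central fiber.
\item At a vertex $w$, the toric variety is $\Spec\CC[\{(m,h):h\ge H_w(m)\}]$, with $\tau$ the monomial of exponent $(0,1)$ and with strata matched according to $\Sigma_w$.
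\end{itemize}
\end{definition}

\begin{example}
The pencil $\theta_0\cdots\theta_4=\tau\sum\theta_i^5$ is a positive toric degeneration, with $\Phi$ the boundary of a $4$-simplex. The charts exist because $\sum\theta_i^5$ is positive on $\Phi$.
\end{example}

Over $\CC[[t]]$, we use the term \emph{toric degeneration} as in \cite[Definition 4.1]{GS1}. The family is proper and flat with normal generic fiber. Its central fiber is glued from toric varieties, and it is \'etale locally toric away from a set of relative codimension two which contains no stratum. The cells of its \emph{dual intersection complex} are the polytopes whose cones define the local toric models.

We refer to \cite[Definition 1.60]{GS1} for the notion of a \emph{simple} (and in particular positive) $\Phi$. Simplicity attaches to each cell $F$ lattice simplices $\Gamma_1,\dots,\Gamma_r$ in its tangent space, the \emph{monodromy simplices}, such that the convex hull of $\bigcup\Gamma_i\times\{e_i\}$ is a simplex whose only lattice points are its vertices. We say that the monodromy simplices are standard, or that $\Phi$ is \emph{unimodular}, if this is always a standard simplex. For $n=3$ it has dimension at most two, so every simple $\Phi$ is unimodular.

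\section{B-model}\label{sec: B}

In this section we characterize the coordinate ring of a toric degeneration by its expansions over $\Phi^\circ$.

For $u\in\Phi^\circ$, let $\cO_u(k)$ be the space of series $\sum c_pz^p$ with complex coefficients, indexed by the branches $p$ of $kH$ at $u$, such that the $p$ with $c_p\ne0$ tend to $+\infty$ uniformly on some neighborhood of $u$. Multiplication adds exponents, and $t$ acts as $z^1$. The \emph{valuation} and \emph{initial form} of a nonzero series are
$$\nu_u=\min\{p(u):c_p\neq0\},\qquad \ini_u=\sum_{p(u)=\nu_u}c_pz^p.$$
The same series also has a valuation and an initial form at every $u'$ near $u$.

\begin{definition}\label{def: coordinate}
A \emph{coordinate algebra} for $(\Phi,H)$ consists of finite dimensional $\KK$-vector spaces $A_{ij}$ for $0\le i<j$, associative products $A_{jl}\otimes A_{ij}\to A_{il}$, and elements $\ini_u(s)\in\cO_u(j-i)$ for all $u\in\Phi^\circ$ and nonzero $s\in A_{ij}$. We require:
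\begin{enumerate}
\item $\dim A_{ij}\ge|B_{j-i}|$.
\item For every $u$ and $N$ there is an \emph{expansion} at $u$. This is a collection of injective $\KK$-linear maps $\psi:A_{ij}\to\cO_u(j-i)$ for $j\le N$, respecting products, such that $\ini_{u'}(s)=\ini_{u'}\psi(s)$ for all $u'$ in a neighborhood of $u$.
\end{enumerate}
We write $\nu_u(s)$ for the valuation of $\ini_u(s)$, and $\nu(s)$ for the resulting function of $u$.
\end{definition}

Expansions at different points are compared only through their initial forms. The definition therefore allows arbitrary wall-crossing.

\begin{assumption}\label{ass: ample}
The ring $\bigoplus_k\Gamma(Y_0,\cO(k))$ is generated in degree one with quadratic relations, and $\cO(k)$ has no higher cohomology for $k>0$.
\end{assumption}

This holds after $H$ is replaced by a multiple. On the other side, that replacement is a base change $\tau\mapsto\tau^d$, which does not change $X$.

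\begin{theorem}\label{thm: reconstruction}
Given a coordinate algebra, there is a projective toric degeneration $\cY$ over $\CC[[t]]$, with central fiber $Y_0$ and dual intersection complex $\Phi$, a line bundle $\cL$ extending $\cO(1)$, and multiplicative isomorphisms
$$A_{ij}\cong\Gamma(\cY_\KK,\cL^{j-i}).$$
An expansion $\psi$ at a vertex $w$, with $N\ge2$, identifies $\Spf\CC[\ZZ^n][[t]]$ with the formal neighborhood of the open orbit of $Y_w$, so that $\psi$ becomes restriction of sections.
\end{theorem}

We prove this in the next two subsections.

\subsection{The central fiber}

\begin{lemma}\label{lem: concave}
Let $s\neq0$, and let $\Delta$ be a maximal cell.
\begin{enumerate}
\item The function $\nu(s)$ is continuous on $\Phi^\circ$ and concave on $\Delta^\circ$.
\item Suppose $u$ lies in $\Delta^\circ$ or is a vertex of $\Delta$, and $z^p$ occurs in $\ini_u(s)$. Then the affine function $p|_\Delta$ satisfies $p\ge\nu(s)$ on $\Delta^\circ$.
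\item If $\ini_u(s)=cz^p$ and $\ini_{u'}(s)=c'z^p$ with $u,u'\in\Delta^\circ$, then $c=c'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Locally $\nu(s)$ is the minimum of finitely many branches, which gives (1). In (2), the convex function $p-\nu(s)$ vanishes at $u$ and is nonnegative nearby, so it is nonnegative along every segment from $u$. In (3), the set where $\nu(s)=p$ is convex and contains neighborhoods of $u$ and $u'$. On its interior, the initial form is a locally constant multiple of $z^p$.
\end{proof}

Let $\cA_{ij}\subset A_{ij}$ consist of those $s$ with $\nu_w(s)\ge0$ at every vertex. The $\nu_w$ take integer values, so this is a $\CC[[t]]$-lattice. For $s\in\cA_{ij}$, put $r_w(s)=\ini_w(s)$ if $\nu_w(s)=0$, and $r_w(s)=0$ otherwise. The maps $r_w$ are linear and multiplicative, and together they are injective on $\cA_{ij}/t$.

\begin{proposition}\label{prop: central}
The maps $r_w$ identify $\cA_{ij}/t$ with $\Gamma(Y_0,\cO(k))$, where $k=j-i$.
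\end{proposition}
\begin{proof}
Let $s\in\cA_{ij}$. By concavity $\nu(s)\ge0$ on each $\Delta^\circ$, hence on $\Phi^\circ$. So each exponent of $r_w(s)$ is nonnegative near $w$, and $r_w(s)\in\Gamma(Y_w,\cO(k))$.

Let $w,w'$ be vertices of a cell $F$, and let $g,g'$ be the restrictions of $r_w(s),r_{w'}(s)$ to $Y_F$. We claim:
\begin{equation}\label{eq: transport}
\text{if $g$ is zero or a monomial, then $g'=g$.}
\end{equation}
Suppose $g\ne0$. Take a generic vector $\xi$ in the fan $\Sigma_F$. It lies in the cone of some $\Delta\supset F$, and we lift it to a tangent vector of $\Delta$. Let $cz^p$ be the term of $g$ which minimizes $p(\xi)$. If $\zeta$ points from $w$ into the interior of $F$, then $\ini_u(s)=cz^p$ at $u=w+\epsilon\zeta+\epsilon^2\xi$ for small $\epsilon>0$.

By Lemma \ref{lem: concave}(2) we have $0\le\nu(s)\le p$ on $\Delta^\circ$. So $\nu(s)$ vanishes along $F$ near $w'$, and $g'\neq0$. Let $c'z^{p'}$ be the term of $g'$ which minimizes $p'(\xi)$. The same lemma gives $p'(u)\ge\nu_u(s)=p(u)$, that is, $p'(\xi)\ge p(\xi)$. By symmetry equality holds. Hence $p=p'$, and $c=c'$ by Lemma \ref{lem: concave}(3). Since $\Sigma_F$ is complete, $g$ and $g'$ have the same extremal terms. This proves \eqref{eq: transport}.

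Choose a vertex $w_F$ of each cell, and let $e_F(s)\in\CC^{B_k(F)}$ record the coefficients of $r_{w_F}(s)$ indexed by $B_k(F)$. By \eqref{eq: transport} and descending induction on $F$, for any vertex $w\in F$ we have
$$r_w(s)|_{Y_F}=0\iff e_G(s)=0\ \text{ for all }G\supset F.$$
Taking $F$ to be a vertex, we see that $e:\cA_{ij}/t\to\CC^{B_k}$ is injective. By Definition \ref{def: coordinate}(1), it is bijective.

It follows that the kernel of $s\mapsto r_w(s)|_{Y_F}$ has codimension $\sum_{G\supset F}|B_k(G)|$, which is the dimension of $\Gamma(Y_F,\cO(k))$. So this map is surjective. Then $\cA_{ij}/t$ is spanned by elements whose image is zero or a monomial, and \eqref{eq: transport} shows that the map is independent of $w\in F$. Thus the $r_w(s)$ glue to a section on $Y_0$, and we conclude by comparing dimensions.
\end{proof}

We have not assumed that $A$ is commutative in any sense. To obtain a scheme, we use truncated point modules, as in \cite{ATV}. For $N\ge2$, let $\cY_N$ be the moduli space over $\CC[[t]]$ of line bundles $\cM_0=\cO,\cM_1,\dots,\cM_N$ with surjections $\cA_{ij}\otimes\cM_i\to\cM_j$ compatible with products. By Nakayama's lemma, the $\cA_{i,i+1}$ generate $\cA$. So $\cY_N$ is a closed subscheme of $\prod_{i<N}\PP(\cA_{i,i+1})$.

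\begin{lemma}\label{lem: scheme}
The scheme $\cY=\cY_N$ is flat, has central fiber $Y_0$, and is independent of $N$. With $\cL=\cM_1$, we have $\cM_i\cong\cL^i$ and $\cA_{ij}\cong\Gamma(\cY,\cL^{j-i})$.
\end{lemma}
\begin{proof}
Modulo $t$, the commutation relations force the points in consecutive projective spaces to agree, and the remaining quadrics cut out $Y_0$. So the central fiber is $Y_0$, and $\cM_i$ restricts to $\cO(i)$.

An expansion at $w$, divided by the appropriate powers of $z^{H_w}$, gives multiplicative maps $\cA_{ij}\to\CC[\ZZ^n][[t]]$. Their images contain units, so they define a morphism $\Spec\CC[\ZZ^n][[t]]\to\cY_N$. Modulo $t$, this is the inclusion of the open orbit of $Y_w$. These morphisms factor through the flat subscheme cut out by the ideal $I$ of $t$-power torsion. Since $Y_0$ is reduced, that subscheme has central fiber $Y_0$. Hence $I/tI=0$, and $I=0$.

The projections $\cY_{N+1}\to\cY_N$ are now maps of flat projective schemes which are isomorphisms on central fibers, so they are isomorphisms. We have $\cM_i\cong\cL^i$ because $H^1(Y_0,\cO)=0$. Finally, $\cA_{ij}\to\Gamma(\cY,\cL^{j-i})$ is an isomorphism modulo $t$, by Assumption \ref{ass: ample} and Proposition \ref{prop: central}.
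\end{proof}

The maps from the formal tori are open immersions, as they are so modulo $t$ and both sides are flat. This is the last assertion of Theorem \ref{thm: reconstruction}.

\subsection{The zero-dimensional strata}

So far $\cY$ could be the trivial deformation. We now use the interior of a maximal cell $\Delta$ to determine it near the point $Y_\Delta$. Let $P$ be the monoid of integral affine functions which are nonnegative on $\Delta$.

\begin{proposition}\label{prop: toric}
There is an isomorphism $\CC[[P]]\cong\widehat\cO_{\cY,Y_\Delta}$ sending $z^1$ to $t$. Modulo $t$, it sends each $z^p$ to the corresponding monomial on $Y_0$ times a unit.
\end{proposition}
\begin{proof}
Let $s_\Delta\in\Gamma(\cY,\cL)$ lift the basis element indexed by the unique element of $B_1(\Delta)$. By Lemma \ref{lem: concave}, its initial form is $1$ throughout $\Delta^\circ$, in whichever $\cA_{i,i+1}$ we regard it. By commuting a section past powers of $s_\Delta$, we see that its initial forms on $\Delta^\circ$ do not depend on the $\cA_{ij}$ in which we regard it either.

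Let $S$ be the ring of functions on the affine open set $s_\Delta\neq0$, and put $\ini_u(s/s_\Delta^k)=\ini_u(s)$. Each $\nu_u$ is then a nonnegative valuation on $S$, and $S/t=\CC[P]/(z^1)$. By Lemma \ref{lem: concave}(2):
\begin{equation}\label{eq: support}
\text{if $z^p$ occurs in some $\ini_u(x)$, or in $x \bmod t$, then $p\ge\nu(x)\ge 0$ on $\Delta^\circ$.}
\end{equation}
In particular, all initial forms lie in $\CC[P]$. Fix $u_0\in\Delta^\circ$ at which distinct elements of $P$ take distinct values.

\vspace{2mm}
{\bf Step 1}: \emph{Every $z^p$ with $p\in P$ is an initial form at $u_0$.}

Let $S_{>a}=\{\nu_{u_0}>a\}$. Put $\ell(a)=\dim S/S_{>a}$, and let $\ell_P(a)$ be the number of $p\in P$ with $p(u_0)\le a$. By \eqref{eq: support}, we have $\ell(a)\le\ell_P(a)$. Also by \eqref{eq: support}, the image of $S_{>a}$ in $S/t$ involves only monomials with $p(u_0)>a$. Therefore
$$\ell(a)-\ell(a-1)=\dim S/(tS+S_{>a})\ge\ell_P(a)-\ell_P(a-1).$$
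Summing, we find that equality holds throughout.

Let $\widehat S=\varprojlim S/S_{>a}$. The equalities show that its associated graded ring is $\CC[P]$, and that $\widehat S/t=\widehat\cO_{Y_0,Y_\Delta}$. As $\widehat S$ has no $t$-torsion, the natural map $\widehat\cO_{\cY,Y_\Delta}\to\widehat S$ is an isomorphism. On a compact subset of $\Delta^\circ$, concavity and nonnegativity give $\nu_u\ge c\,\nu_{u_0}$ for some $c>0$. So the valuations, the initial forms and \eqref{eq: support} extend to $\widehat S$ by continuity.

\vspace{2mm}
{\bf Step 2}: \emph{For each $p\in P$ there is $x_p\in\widehat S$ with $\ini_u(x_p)=z^p$ for all $u\in\Delta^\circ$.}

The argument is a version of the Gr\"obner walk \cite{CKM}. Let $g$ run over a finite generating set of $P$, and choose $x_g\in S$ with $\ini_{u_0}(x_g)=z^g$. For any other $q\in P$, let $x_q$ be a corresponding product of the $x_g$. Since $\nu(x_g)\le g$ and $\nu(x_g)$ is concave, the set
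$$C=\{u\in\Delta^\circ:\nu_u(x_g)=g(u)\text{ for all }g\}$$
is convex. It is a union of closed chambers for the hyperplanes $\{q=g\}$, $q\in P$, which form a locally finite arrangement in $\Delta^\circ$.

Let $u\in\Delta^\circ$ be a boundary point of $C$ which lies on just one hyperplane. For every generator, and hence for every $q\in P$, we have
$$\ini_u(x_q)=z^q+\big(\text{terms $z^{q'}$ with $q'(u)=q(u)$ and $q'(u_0)>q(u_0)$}\big).$$
This system is triangular. So there is a finite sum
$$x_g'=x_g-\sum c_qx_q,\qquad q(u)=g(u),\quad q(u_0)>g(u_0),$$
with $\ini_u(x'_g)=z^g$. For each $q$ in the sum, $\{q=g\}$ is the supporting hyperplane of $C$ at $u$, so $q\ge g$ on $C$. Thus replacing the $x_g$ by the $x_g'$ enlarges $C$ to contain a neighborhood of $u$.

Let $D\subset\Delta^\circ$ be a compact convex neighborhood of $u_0$. If $C$ does not contain $D$, then a generic segment from $u_0$ to $D\setminus C$ leaves $C$ at such a point $u$. As $D$ meets finitely many chambers, we reach $C\supset D$ in finitely many steps. Hence
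$$\{x\in\widehat S:\ \ini_{u_0}(x)=z^g,\ \ \nu(x)\ge g\text{ on }D\}$$
is a nonempty closed affine subspace of $\widehat S$. These subspaces decrease as $D$ grows, and $\widehat S$ is linearly compact, so they have a common element. This is the required $x_g$.

\vspace{2mm}
{\bf Step 3}: \emph{The $x_p$ can be chosen multiplicatively.}

Suppose $\nu(x)\ge p$ on $\Delta^\circ$, and let $\ini_{u_0}(x)=cz^q$. Then $q-p\in P$ by \eqref{eq: support}. The element $x-cx_px_{q-p}$ still has $\nu\geq p$, and has larger valuation at $u_0$. Iterating, we see that $x_p$ divides $x$.

So each product $x_px_q$ lies in $(1+\fm)x_{p+q}$, where $\fm$ is the maximal ideal. The group generated by $1+\fm$ and the $x_p$ is therefore an extension of the lattice $P^{gp}$ by $1+\fm$. Choose a splitting which sends the primitive element $1$ to $t$. It gives a map $\CC[[P]]\to\widehat S$, which is an isomorphism on associated graded rings and hence an isomorphism.

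Finally, if $z^p$ is nonzero modulo $t$, then the reduction of $x_p$ contains $z^p$ by the equalities of Step 1. It is divisible by $z^p$ by \eqref{eq: support}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: reconstruction}]
By Proposition \ref{prop: toric} and Artin approximation, $\cY$ is \'etale locally toric at each zero-dimensional stratum. The locus where it is not toric is closed. It contains no stratum and no smooth point of $Y_0$, so it has relative codimension at least two. The generic fiber is then connected, Cohen--Macaulay and regular in codimension one, hence normal. So $\cY$ is a toric degeneration. Proposition \ref{prop: toric} identifies the maximal cells of its dual intersection complex with the $\Delta$, compatibly with the fans of the $Y_w$. The remaining assertions were proved in and after Lemma \ref{lem: scheme}.
\end{proof}

\subsection{Smoothness}

Gross and Siebert found local models for the central fiber of a simple toric degeneration, and studied the deformations which locally agree with the deformations of these models \cite[Section 2]{GS2}. Our $\cY$ does not come with such a description. We show that it is automatic.

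\begin{theorem}\label{thm: smooth}
A toric degeneration $\cY$ over $\CC[[t]]$ with unimodular dual intersection complex has smooth generic fiber.
\end{theorem}

Let $y$ be a closed point in the open orbit of $Y_F$, and put $S=\widehat\cO_{\cY,y}$. Let $M$ be the tangent lattice of $F$, and put $\Gamma_0=F$ and $q=n-\dim F$. The local model depends on lattice polytopes $\Gamma_1,\dots,\Gamma_q\subset M_\RR$, consisting of some of the monodromy simplices of $F$ together with points. Let $P'$ be the monoid of integral linear functions on $M\oplus\ZZ^{q+1}$ which are nonnegative on every $\Gamma_i\times\{e_i\}$. Put $S'=\CC[[P']]$ and $t=z^{e_0^*}$.

By \cite[Theorem 5.4]{GS1} and \cite[Theorem 2.6]{GS2}, for a suitable such model there is an isomorphism
$$\iota:S'/t\cong S/t$$
which matches the components $Y_w$, $w\in F$. At the generic points of the strata, it lifts to an isomorphism of log structures over the standard log point. We will lift $\iota$ to an isomorphism $S'\cong S$.

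By unimodularity, the vertices of the $\Gamma_i\times\{e_i\}$ with $i\ge1$ are part of a lattice basis. Passing to a dual basis, we get
\begin{equation}\label{eq: generic}
\CC[P'][t^{-1}]=\CC[t^{\pm1}][x_1,\dots,x_a,\ y_1^{\pm1},\dots,y_b^{\pm1}].
\end{equation}
The exponent of each $x_l$ and $y_l^{\pm1}$ takes only the values $0$ and $1$ on these vertices. For a function $f$ of order $n_w$ along $Y_w$, we call $(f/t^{n_w})|_{Y_w}$ its \emph{leading coefficient} there.

\begin{lemma}\label{lem: lift}
Let $z^\xi$ be one of the $x_l$ or $y_l^{\pm1}$. There is an element of $S[t^{-1}]$ with the same order and, under $\iota$, the same leading coefficient as $z^\xi$ along every $Y_w$.
\end{lemma}
\begin{proof}
The orders are $n_w=\xi(w,e_0)$. Let $\cF$ and $\cF'$ be the reflexive modules $\cO(-\sum n_wY_w)$ over the normal rings $S$ and $S'$. Dividing by $t^{n_w}$ and restricting to $Y_w$ embeds both $\cF/t$ and $\cF'/t$ in the total ring of fractions of $S/t$.

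First, $\cF'$ is Cohen--Macaulay. To see this, take $c\geq\max|n_w|$ and a small rational $\epsilon>0$, and put
$$\beta=(1-\epsilon)\Big(\xi-\sum_{i\ge1}e_i^*\Big)-c\epsilon\, e_0^*.$$
Rounded up, $\beta$ takes the value $n_w$ at $(w,e_0)$, and the value $0$ at the vertices of the other $\Gamma_i\times\{e_i\}$. So the exponents of $\cF'$ are the lattice points of the translated cone $\beta+P'_\RR$. Such a module is Cohen--Macaulay, being a direct summand of $\CC[[\frac1dP']]$ for suitable $d$; compare \cite{BG}.

Next, $\cF$ is Cohen--Macaulay at the points of codimension at most two in $\Spec S/t$. At smooth points it is free. It is also free at the generic points of strata, since $\cY$ is toric there and $w\mapsto n_w$ is integral affine. Any remaining point lies on the open stratum of an edge $ww'$, say of lattice length $\kappa$ and primitive direction $v$. There $S$ is a deformation of a node, so after completion it has an equation
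$$\alpha\alpha'=t^\kappa f,\qquad t\nmid f.$$
The log structure at the generic point of the stratum determines $f \bmod t$. We have $n_{w'}-n_w=\kappa\,\xi(v)$. If $f$ is a unit, then $\cF$ is free. Otherwise the corresponding function in the model is not a unit either, so some $\Gamma_i$ with $i\ge1$ has an edge parallel to $v$. Then $|\xi(v)|\le1$. So $\cF$ is free, or is isomorphic to $(\alpha,t^\kappa)$ or $(\alpha',t^\kappa)$. These ideals are Cohen--Macaulay, since their quotient rings are Cohen--Macaulay of codimension one.

At the generic point of the stratum of an edge, both $\cF/t$ and $\cF'/t$ are obtained by gluing the two branches by the same power of $f\bmod t$. Hence the two modules agree in codimension one. As both are $S_2$ outside a closed set $W\subset\Spec S/t$ of codimension at least three, they agree outside $W$.

Put $U=\Spec S\setminus W$. Since $\cF'/t$ has depth at least three along $W$,
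$$H^0(U,\cF/t)=\cF'/t,\qquad H^1(U,\cF/t)=0.$$
Thus $t$ acts surjectively on $H^1(U,\cF)$. This module is finitely generated by Grothendieck's finiteness theorem \cite[VIII.2.3]{SGA2}, because $\cF$ is reflexive and $W$ has codimension at least four in $\Spec S$. So it vanishes, and $\cF=H^0(U,\cF)$ surjects onto $\cF'/t$. Any preimage of $z^\xi$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: smooth}]
The product of the lifts of $y_l$ and $y_l^{-1}$ lies in $1+tS$, so these lifts are invertible in $S[t^{-1}]$. By \eqref{eq: generic}, the lifts of the $x_l$ and $y_l$ define a homomorphism $\CC[P']\to S[t^{-1}]$. It preserves the orders and leading coefficients of all monomials. So it lands in the normal ring $S$, and it reduces to $\iota$ modulo $t$. By flatness, $S'\cong S$.

Now \eqref{eq: generic} shows that $S[t^{-1}]$ is regular. By properness, every point of the generic fiber specializes to some $y$.
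\end{proof}

\section{A-model}\label{sec: A}

Fix a positive toric degeneration of type $(\Phi,H)$, with smooth fiber $X$.

\begin{theorem}\label{thm: A}
There are graded spin Lagrangian rational homology spheres $L_0,L_1,\dots$ in $X$, and a coordinate algebra $A$ for $(\Phi,H)$, with the following property. For $i<j$, the space $HF^*(L_i,L_j)$ is concentrated in degree zero, and it is identified with $A_{ij}\otimes_\KK\Lambda$ compatibly with products.
\end{theorem}

\subsection{Review of Floer theory}\label{sec: floer}

We use the Fukaya category of \cite{FOOO,Fukaya-cyclic,Fukaya-corr,AFOOO}, through the following general properties.

\begin{enumerate}
\item[(F1)] A finite collection of closed graded spin Lagrangians in general position, with a tame almost complex structure and auxiliary choices, determines a unital filtered $A_\infty$ category. We use the canonical model, in which the endomorphisms of $L$ are carried by $H^*(L)$. The operations are sums over classes $\beta$ of holomorphic polygons, weighted by $T^{\omega(\beta)}$ and by the holonomies of unitary rank one local systems. Inserting $b\in H^1(L;\Lambda_+)$ has the same effect as multiplying the local system by $e^b$; this is the divisor axiom. There is a Calabi--Yau pairing of degree $n$.

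\item[(F2)] The construction is compatible with enlarging the collection. A path of choices gives a filtered equivalence which is the identity modulo positive energy, and whose homotopy class does not depend on the path. Hamiltonian isotopic Lagrangians give isomorphic objects over $\Lambda$.

\item[(F3)] A nonzero homologically smooth full subcategory split-generates every other object. This is automatic generation for Calabi--Yau manifolds \cite{Ganatra,Sanda}, which rests on the generation criterion of \cite{AFOOO}.

\item[(F4)] If an antisymplectic involution acts by inversion on a Lagrangian torus of Maslov class zero, then every $b\in H^1\otimes\Lambda_+$ is a bounding cochain \cite[Section 1.1]{Solomon}.
\end{enumerate}

We form $\Fuk(X)$ from the homotopy colimit along any increasing sequence of finite collections which eventually contains each $L_k$, up to Hamiltonian isotopy.

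A graded rational homology sphere of dimension at least three is unobstructed, with bounding cochain zero, since $H^1=H^2=0$. For a torus as in (F4), the curvature is an analytic function on the affinoid torus of unitary local systems. By the divisor axiom it vanishes near the trivial local system, so it vanishes identically. Thus every unitary local system is unobstructed. Differentiating, we see also that every class in $H^1$ of the torus is a Floer cocycle.

We choose signs in action-angle coordinates so that a nondegenerate minimum of $f'-f$ gives a morphism of degree zero from the graph of $df$ to the graph of $df'$. Hamiltonian vector fields are normalized so that the time one flow of a function $f$ on the base is translation by $df$.

\subsection{The torus fibration}

The toric chart at a vertex $w$ need not respect the torus actions on the components of $X_0$. We correct this by a small nonholomorphic change of the embedding. For a lattice point $m$ in the star of $w$, let $y_m$ be the monomial of exponent $(\mu_w(m),H_w(m))$ in the chart. For all other $m$, set $y_m=0$.

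\begin{lemma}\label{lem: straighten}
After shrinking $\DD$, there is a smooth map $j:\cX\to\PP$, homotopic to the projection and commuting with conjugation, with the following properties.
\begin{enumerate}
\item It maps $X_0$ homeomorphically to itself, preserving $\Phi$ and each stratum.
\item Near each vertex it is given by $[c_my_m]$, for constants $c_m>0$.
\item The form $\Omega=j^*\omega_{FS}$ satisfies $\Omega(v,Jv)\ge\frac12|v|^2$ on the fibers.
\item Let $e$ be a Laurent monomial in the $\theta_m$, $m\in F$, which equals $1$ on $O_F$. Near any point of $O_F$, the function $e\circ j-1$ is $\tau$ times a smooth function.
\end{enumerate}
\end{lemma}
\begin{proof}
Work near $w$, in the coordinates $\theta_w=1$. On each component of $X_0$, the functions $y_m$ and $\theta_m$ either both vanish or have the same divisor. So they differ on $X_0$ by a unit, which is positive at $w$. We may therefore write
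$$c_my_m=\theta_m(1+a_m)+\tau b_m,$$
where $a_m,b_m$ are real holomorphic functions on the ambient space and $a_m(w)=0$. Let $\chi$ be a cutoff function of $|\theta|/r$, equal to $1$ near $w$, and put
$$j_m=\theta_m(1+a_m)^\chi+\chi\tau b_m.$$
For fixed $\tau$, this map of the ambient space is within $O(r+|\tau|/r)$ of the identity in the $C^1$ norm. Taking $r$ small and then $\tau$ small gives (2) and (3).

On each component of $X_0$, the $1+a_m$ satisfy the monomial relations among the nonzero $\theta_m$. So do their real powers, which gives (1). For (4), note that $e(\theta)-1$ and $e(1+a)-1$ are holomorphic and vanish on $X_0$ near the point, so they are divisible by $\tau$.
\end{proof}

By Moser's theorem, we may use $\Omega$ in place of $\omega_{FS}$ on the fibers. From now on we regard $\cX$ as mapped to $\PP$ by $j$. Consider the functions on $\PP$ given by
$$\mu_w=\sum\lambda_m\,\mu_w(m),\qquad\eta_w=\sum\lambda_m\,H_w(m),$$
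where $m$ runs over the lattice points in the star of $w$. On that star, they restrict to the chart $\mu_w$ and to $H_w$. Near $w$ in $\cX$, they form the moment map for the compact torus of the toric chart, and $\mu_w$ generates the subtorus which preserves $\tau$.

In logarithmic coordinates on $X_\tau$, the map $\mu_w$ is the gradient of a strictly convex function. It is bounded away from zero on the boundary of the chart, as this is so on $X_0$. Hence, for $U_w$ and $\tau_0$ small, it is a Lagrangian torus fibration over $U_w$ whenever $0<|\tau|\le\tau_0$.

We identify the $X_\tau$ for $0<\tau\le\tau_0$ with $X=X_{\tau_0}$ by parallel transport along the real axis. As in \cite{Ruan,HaKa}, transport from $\tau=0$ embeds each open orbit $O_\Delta$ symplectically in $X$, and so gives a torus fibration over all of $\Delta^\circ$. Near $w$, the transport is equivariant and preserves $\mu_w$. So these fibrations glue to a fibration
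$$\pi:X^\circ\to\Phi^\circ$$
of an open subset of $X$, inducing the given affine structure. We write $T_u$ for its fibers, and give them the spin structure of the invariant framing.

Conjugation acts on each $T_u$ by inversion. The Maslov class vanishes, because near $w$ a generator of the relative dualizing sheaf is a unit times the invariant volume form. Thus (F4) applies.

The nonnegative real parts of the charts of Definition \ref{def: positive} agree on overlaps, since each is the unique local sheet of the real locus over $\tau\geq0$ which is adjacent to $\Phi$. They form a topological manifold with boundary $\Phi$, whose interior is fibered by $\tau$. The fiber $L\subset X$ is a closed Lagrangian, being fixed by conjugation. Comparing with a collar of the boundary, we see that it is homotopy equivalent to $\Phi$. So $L$ is a spin rational homology sphere. It is a section of $\pi$, and we take it as the zero section.

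The bundle $j^*\cO(1)$ has curvature $\Omega$, and the normalization of $\sum\theta_m$ is a flat unit section along $L$. Its holonomy in $T_u$ around the slope of an integral affine function $a$ is $e^{2\pi i a(u)}$. Suppose another Lagrangian section, locally the graph of $df$, carries a flat unit section. We compare the two flat sections by transport in $T_u$ along the segment from $0$ to $df(u)$. By Stokes' theorem, their ratio is $e^{2\pi i(f(u)+c)}$ for a constant $c$. We call $f$ a \emph{normalized primitive} if $c\in\ZZ$. Normalized primitives are unique up to integral affine functions.

\subsection{Monodromy and Lagrangian sections}

Let $\varphi$ be parallel transport of $X_\tau$ around the circle of radius $\tau$, in the direction opposite to the rotation generated by $\eta_w$. The horizontal part of that rotation is obtained by subtracting the Hamiltonian vector field of $\eta_w|_{X_\tau}$. Hence
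\begin{equation}\label{eq: monodromy}
\text{over $U_w$, the map $\varphi$ is the time one flow of $\eta_w|_{X_\tau}$.}
\end{equation}
Elsewhere we need much less information. Let $\cU\subset X_0$ be the neighborhood of $\Phi$ covered by the toric charts.

\begin{lemma}\label{lem: limit}
As $\tau\to0$, the following hold for the metric of $\PP$.
\begin{enumerate}
\item The displacement of $\varphi$ tends to zero, uniformly near compact subsets of $\cU$.
\item Let $G$ be a smooth function of the $\lambda_m$. Consider the flow on $X_0$ which translates the compact torus orbits in each $O_F$ with velocity $d(G|_F)$. The Hamiltonian flows of $G|_{X_\tau}$ converge to this flow, uniformly along trajectories in compact subsets of $\cU$.
\end{enumerate}
Over compact subsets of the $\Delta^\circ$, the convergence is smooth.
\end{lemma}
\begin{proof}
Let $x\in O_F\cap\cU$. In a toric chart there is a holomorphic vector field which lifts $\tau\partial_\tau$ and vanishes at $x$. The horizontal lift is obtained by subtracting its $\Omega$-projection to the fiber, whose norm is bounded by a constant times that of the field, by Lemma \ref{lem: straighten}(3). So the horizontal lift tends to zero at $x$. This gives (1).

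Let $\Pi$ be a limit at $x$ of tangent spaces of the $X_\tau$. It is symplectic by Lemma \ref{lem: straighten}(3), and it contains $T_xO_F$ because the chart is a product. By Lemma \ref{lem: straighten}(4), it is contained in the sum of $T_xO_F$ and the coordinate directions $\theta_m$, $m\notin F$. These directions are $\omega_{FS}$-orthogonal to $T_xO_F$ and are killed by $dG$. So the Hamiltonian vector of $G$ in $\Pi$ is its Hamiltonian vector in $O_F$.

Any limit of trajectories is therefore an integral curve of the stated vector field on $X_0$. The $\lambda_m$ are constant along such a curve, so it stays in one compact orbit and is determined by its initial point. This gives (2). The last assertion holds because $\cX\to\DD$ is smooth along $O_\Delta$.
\end{proof}

We will use a Hamiltonian flow to push all intersections of the $\varphi^k(L)$ into the charts at the vertices. Assign distinct real numbers to the vertices, and let $h:\Phi\to\RR$ be the largest function with these values which is convex on each cell. It is continuous and piecewise affine. On each cell $F$ it has a unique minimum, at the lowest vertex $w_F$.

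For small $\delta>0$, the function $H_w+\delta h$ is convex near $\overline U_w$, since $H_w$ has a positive kink across each wall of $\Sigma_w$. Using a mollifier $\varrho_\epsilon$ of radius $\epsilon$ in the coordinates $\mu_w$, put
$$f_w=(H_w+\delta h)*\varrho_\epsilon+\epsilon|\mu_w|^2.$$
This is strictly convex on $U_w$. Choose smooth functions $\chi_w$ of the $\lambda_m$ which form a partition of unity, subordinate on $\Phi$ to the open stars, with $\chi_w=1$ near $\overline U_w$. Near $X_0$, define
$$G=\sum_w\chi_w\cdot(f_w\circ\mu_w-\eta_w).$$
Let $\phi$ be the composition of $\varphi$ with the time one flow of $G|_{X_\tau}$, and put $L_k=\phi^k(L)$, with the transported spin structure. By \eqref{eq: monodromy},
\begin{equation}\label{eq: graph}
\text{over $U_w$, the Lagrangian $L_k$ is the graph of $k\,df_w$.}
\end{equation}
Since $H^1(L;\RR)=0$, the Hamiltonian isotopy class of $L_k\subset X$ does not depend on $\delta$, $\epsilon$ or $\tau$.

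Exhaust $\Phi^\circ$ by an increasing sequence of open sets, which we call \emph{cores}. Each is the union of the $U_w$ with one relatively compact convex open subset of each $\Delta^\circ$, meeting $U_w$ for every vertex $w\in\Delta$.

\begin{proposition}\label{prop: sections}
Fix $N$ and a core. For $\delta$, then $\epsilon$, then $\tau$ sufficiently small, the following hold.
\begin{enumerate}
\item For $k\le N$, the Lagrangian $L_k$ is a section over the core. There is a continuous function $g_k$ on the core such that its normalized primitives are the $p+g_k$, where $p$ is a branch of $kH$.
\item For $i<j\le N$, the Lagrangians $L_i$ and $L_j$ meet only over the $U_w$. The intersections are transverse and have degree zero, and there are at least $|B_{j-i}|$ of them.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $x$ lie in the interior of a cell $F$ of positive dimension. Near $x$, a vector $\zeta$ tangent to $F$ defines a constant vector field on every cell, and $H_w$ is linear along it for each $w\in F$. Put $\zeta_x=w_F-x$. Convexity on each cell gives $\partial_{\zeta_x}h\le-c_x<0$ almost everywhere near $x$.

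On $\Phi$ we have $G-\delta h=\sum\chi_w(f_w-H_w-\delta h)$, and each bracket is $O(\epsilon)$. So the derivatives of the $\chi_w$ contribute only $O(\epsilon)$ to $dG$. Mollification preserves bounds on derivatives along constant vector fields. Hence, on a neighborhood $V_x\subset\Phi$ of $x$,
\begin{equation}\label{eq: drift}
|\partial_\zeta G|\le (C\delta+O(\epsilon))|\zeta|\quad\text{for $\zeta$ tangent to $F$},\qquad
\partial_{\zeta_x}G\le-c_x\delta+O(\epsilon).
\end{equation}
Here $C$ is a Lipschitz constant for $h$. Cover $\Phi\setminus\bigcup U_w$ by finitely many small $V_x$.

Consider the limit flow of Lemma \ref{lem: limit}, for time at most $N$, starting from a point of $V_x$. The coordinates $\theta_m$ with $m\notin F$ are small, and by \eqref{eq: drift} the relative phases of the others change by $O(N\delta)$. So the trajectory stays in a compact subset of $\cU$, and the lemma applies to $\phi^k|_L$.

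For $1\le k\le N$, the restriction of $k\,dG$ to the tangent space of $F$ is small and nonzero on $V_x$, again by \eqref{eq: drift}. It is therefore not integral, and the limit flow at time $k$ moves every point of $\Phi\setminus\bigcup U_w$ off $\Phi$. Since $\phi$ preserves each $\pi^{-1}(U_w)$, it follows for small $\tau$ that $L\cap\phi^k(L)$ lies over the $U_w$. Applying $\phi^i$, with $k=j-i$, gives the same for $L_i\cap L_j$.

By \eqref{eq: graph}, the intersections over $U_w$ are the critical points of the functions $kf_w+a$, with $a$ integral linear. These are nondegenerate minima. To count them, let $p\in B_k(F)$ and $w=w_F$. The function $p+k\delta h$ has a strict local minimum at $w$ for small $\delta$, because $h$ increases along $F$ and $p$ is positive off $F$. So for small $\epsilon$, the nearby function $kf_w+(p-kH_w)$ has a minimum in $U_w$. Different $p$ give different points.

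Over the core, $L_k$ is a section by \eqref{eq: graph} and Lemma \ref{lem: limit}. We grade the $T_u$ and the $L_k$ so that $L_k\cap T_u$ has degree zero as a morphism to $T_u$. This is possible since the core is connected. The minima then have degree zero, which completes (2).

Finally, lift $\varphi$ to $j^*\cO(1)$ by the connection, and lift the flow of $G$ in the usual way using its Hamiltonian. This gives a flat section along $L_k$. By smooth convergence, over the convex piece of the core in $\Delta^\circ$ there is a normalized primitive which tends to $kG$ as $\tau\to0$. We take this as $g_k$ there. Over $U_w$, there is a normalized primitive $kf_w+c=kH_w+kG+c$ with $|c|\le\frac12$. On each overlap, the difference of these primitives is integral affine and equals $kH_w+c+o(1)$. So for small $\tau$ it equals $kH_w$. Thus $g_k$ extends over $U_w$ as $kG+c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: A}}

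By a \emph{model} of $L_k$ over a core, we mean a Lagrangian provided by Proposition \ref{prop: sections}, or a small Hamiltonian perturbation of one. The proposition shows that $HF^*(L_i,L_j)$ lies in degree zero and has dimension at least $|B_{j-i}|$.

At an intersection point $y$ of two models, the flat sections differ by a phase $e^{2\pi i a(y)}$. Modulo $\ZZ$, the area of a polygon is the sum of the $a(y)$ at its inputs minus the value at its output. So in the basis $T^{-a(y)}y$, all operations and all equivalences of (F2) are defined over $\KK$. This gives the $\KK$-forms $A_{ij}$. It remains to construct the expansions.

\vspace{2mm}
{\bf Step 1}: \emph{The series.} Fix $u$ and $N$. Choose models $L_0,\dots,L_N$ in general position over a core containing $u$, so that the points $x_i=L_i\cap T_u$ are distinct. Fiberwise translation carries $L$ to $L_i$ over the core, respecting spin structures, because $\pi\circ\phi^i|_L$ is close to $\pi|_L$. So the orientation lines of the $x_i$ are canonically identified with one another, continuously in $u$.

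Let $\beta$ be a class of triangles with corners $y\in L_i\cap L_j$, $x_j$ and $x_i$. Its side on $T_u$ is homotopic to the segment between the differentials of two normalized primitives. By Stokes' theorem, there is a unique branch $p_\beta$ of $(j-i)H$, with the slope determined by this side, such that
\begin{equation}\label{eq: area}
\Omega(\beta)=a(y)+p_\beta(u)+g_j(u)-g_i(u).
\end{equation}
Let $n_\beta$ be the coefficient of $\beta$ in the product $m_2(x_j,y)$, and put
$$\psi(T^{-a(y)}y)=\sum_\beta n_\beta z^{p_\beta}.$$
For a unitary local system $\rho$ on $T_u$, the complex $CF(L_i,(T_u,\rho))$ has the single generator $x_i$. Up to the factor $T^{g_j(u)-g_i(u)}$, a class $s\in A_{ij}$ acts on these generators by a scalar $\psi(s)(\rho)$. This is obtained from $\psi(s)$ by replacing each $z^p$ with $T^{p(u)}$ times the corresponding holonomy. These scalars determine the series. So $\psi$ is well defined on cohomology, and it is multiplicative.

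\vspace{2mm}
{\bf Step 2}: \emph{The initial form at $u$ is independent of the Floer data.} Let $\psi'$ be defined by other choices. The equivalence of (F2) sends $(T_u,\rho)$ to $(T_u,\rho e^b)$ for some $b\in H^1(T_u;\Lambda_+)$, and multiplies each $x_i$ by an element of $1+\Lambda_+$. So
$$\psi'(s)(\rho e^b)\in(1+\Lambda_+)\,\psi(s)(\rho).$$
Comparing leading terms for generic $\rho\in(\CC^*)^n$ gives $\ini_u\psi'(s)=\ini_u\psi(s)$. We define $\ini_u(s)$ to be this form, allowing it for now to be zero.

\vspace{2mm}
{\bf Step 3}: \emph{The series computes the initial forms at nearby points.} This is Fukaya's trick \cite{Fukaya-cyclic}. Over a small ball around $u$, the $L_i$ are disjoint sections. So for $u'$ near $u$ there is a $C^1$-small isotopy of $X$, supported over this ball, which preserves every $L_i$ and carries $T_u$ through fibers to $T_{u'}$. Push all Floer data forward along it. The almost complex structure remains tame, and the moduli spaces are unchanged.

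Polygons with boundary on the $L_i$ alone keep their areas. So along this path the structure constants for the $L_i$ are constant, and the induced automorphism of $A_{ij}$ is the identity. The area of a triangle in \eqref{eq: area} becomes the same expression evaluated at $u'$. It is at least half the original area, since the isotopy is $C^1$-small. By Gromov compactness, $\psi(s)$ therefore lies in $\cO_u(j-i)$. It is also the series defined at $u'$ by the transported data. By Step 2, $\ini_{u'}\psi(s)=\ini_{u'}(s)$.

\vspace{2mm}
{\bf Step 4}: \emph{The initial forms are independent of the models.} Let $e$ be an isomorphism, defined over $\KK$, between two models of $L_k$. Steps 1--3 apply to $e$ and $e^{-1}$ over the smaller of the two cores, with values in $\cO_u(0)$. As $\psi(e)\psi(e^{-1})=1$, the form $\ini_u(e)$ is a locally constant monomial.

Its exponent is an affine function on the core, which we claim is constant. It extends to an affine function on each maximal cell, so it has a derivative along each edge. At a vertex where its value is greatest, it is nonincreasing along every edge, hence constant near that vertex. Then the adjacent vertices have the same value, and the claim follows by connectedness.

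We rescale $e$ so that $\ini_u(e)=1$. Isomorphisms with this property are closed under composition and preserve all initial forms. We use them to identify the models. Then $\ini_u(s)$ is defined for all $u\in\Phi^\circ$, independently of $N$.

\vspace{2mm}
{\bf Step 5}: \emph{The maps $\psi$ are injective.} By Step 3, the vanishing of $\psi(s)$ is an open and closed condition on $u$. So given $s\neq0$, it suffices to find one $u$ at which it fails. Write $s=\sum c_yy$ in terms of the intersection points of Proposition \ref{prop: sections}(2), and choose $y_0$ for which $c_{y_0}$ has least valuation.

By the Morse lemma on the base, there are Darboux coordinates at $y_0$ in which $L_i$ is the zero section, $L_j$ is the graph of $d(|x|^2/2)$, and the nearby $T_u$ are cotangent fibers. Take the almost complex structure to be standard in these coordinates. For generic $u$ near $\pi(y_0)$, the chart contains exactly one holomorphic triangle with corner $y_0$, namely a product of planar triangles. It is regular, and its area tends to zero as $u\to\pi(y_0)$.

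Every other contribution to any $m_2(x_j,y)$ contains a bubble or leaves a fixed ball around $y$. By monotonicity, its area is bounded below independently of $u$. So for $u$ close to $\pi(y_0)$, the small triangle gives the unique leading term of $m_2(x_j,s)$, and $\psi(s)\neq0$. \qed

\section{Homological mirror symmetry for toric degenerations}\label{sec: hms}

Apply Theorem \ref{thm: reconstruction} to the coordinate algebra of Theorem \ref{thm: A}. We obtain $\cY$ and $\cL$. Put $Y=\cY\otimes\Lambda$ and $R=\bigoplus_{k\geq 0}\Gamma(Y,\cL^k)$, so that
$$\Hom^*(L_i,L_j)=R_{j-i}=\Hom^*(\cL^i,\cL^j)\qquad(i<j).$$
The dualizing sheaf of $\cY$ is trivial, since it is so on $Y_0$ and $H^1(Y_0,\cO)=0$. By semicontinuity and Serre duality, $H^i(Y,\cL^k)=0$ for $0<i<n$ and all $k$. Thus $R$ is Cohen--Macaulay.

Let $\cE$ be the category with objects $E_0,E_1,\dots$ and $\Hom(E_i,E_j)=R_{j-i}$, where $R_k=0$ for $k<0$. Higher products of these morphisms vanish for degree reasons. So $\cE$ maps to minimal models of both categories, and we get functors
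$$\Fuk(X)\xleftarrow{\ \mathsf F\ }\Tw\cE\xrightarrow{\ \mathsf G\ }\Perf(Y),\qquad \mathsf F(E_i)=L_i,\quad\mathsf G(E_i)=\cL^i.$$
To compare the morphisms in the opposite direction, one needs the nonvanishing of a Massey product; compare \cite{Polishchuk}. We obtain it from the tori.

Choose $s_0,\dots,s_n\in\Gamma(\cY,\cL)$ with generic reductions. Then $s_1,\dots,s_n$ cut $Y_0$ transversely in finitely many points of the open orbits, and $s_0$ vanishes at none of them. Let $K_a\in\Tw\cE$ be the Koszul complex of $s_0,\dots,s_n$, built from $E_a,\dots,E_{a+n+1}$. Evidently $\mathsf G(K_a)=0$.

\begin{proposition}\label{prop: koszul}
We have $\mathsf F(K_a)=0$ for all $a$.
\end{proposition}
\begin{proof}
The zero scheme $Z$ of $s_1,\dots,s_n$ consists of $\CC[[t]]$-points with distinct reductions. Fix expansions at the vertices with $N\ge a+n+1$. By Theorem \ref{thm: reconstruction}, each $y\in Z$ corresponds to a unitary local system on some $T_w$. Call the resulting object $T_y$. Then $\Hom^*(L_i,T_y)$ is one dimensional, and $R$ acts by evaluation at $y$.

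The $T_y$ are pairwise orthogonal. Indeed, two of them are either disjoint, or lie on the same torus and have local systems which differ modulo $\Lambda_+$.

Let $Q$ be the image under $\mathsf F$ of the Koszul complex of $s_1,\dots,s_n$, built from $E_a,\dots,E_{a+n}$ and placed in degrees $-n,\dots,0$. We claim that
\begin{equation}\label{eq: points}
Q\cong\bigoplus_{y\in Z}T_y.
\end{equation}

Since $s_1,\dots,s_n$ vanish at $y$, the space $\Hom^*(Q,T_y)$ is an exterior algebra on generators $e_1,\dots,e_n$. Let $q$ generate its degree zero part. A class $\xi\in H^1(T_w)$ acts on it through $m_3(\xi,\cdot,s_l)$, the other terms vanishing for degree reasons. By the divisor axiom, this action is exterior multiplication by $\sum_l(\partial_\xi s_l)(y)\,e_l$, up to sign.

The Jacobian of $s_1,\dots,s_n$ at $y$ is invertible. So for a basis $\xi_1,\dots,\xi_n$ of $H^1(T_w)$, we have $\xi_1\cdots\xi_n\,q\ne0$. By the Calabi--Yau pairing, there is $q'\in\Hom^0(T_y,Q)$ with $\xi_1\cdots\xi_n\,qq'\neq0$. Then $qq'$ is a nonzero element of $\Hom^0(T_y,T_y)=\Lambda$, so $T_y$ is a summand of $Q$. By orthogonality, $Q\cong\bigoplus T_y\oplus Q'$ for some $Q'$.

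Now compute $\Hom^*(L_i,Q)$ by the spectral sequence of the twisted complex. Its first page has two rows. The row of degree $0$ is a graded piece of the Koszul complex of $R$. By the Calabi--Yau pairing, the row of degree $n$ is dual to another such piece. As $s_1,\dots,s_n$ is a regular sequence, both rows have cohomology only in total degree zero. By Serre duality, the same two rows compute $\Hom^*(\cL^i,\cO_Z)$ on $Y$.

Hence $\Hom^*(L_i,Q)$ has dimension $|Z|$, and $\Hom^*(L_i,Q')=0$ for $a\le i\le a+n$. As $Q'$ is a summand of a complex of these $L_i$, it vanishes. This proves \eqref{eq: points}.

The same argument applies to the complex $Q^+$ with indices raised by one, and $\mathsf F(K_a)$ is the cone of $s_0:Q\to Q^+$. So it lies in the category generated by the $T_y$. It has no morphisms to any $T_y$, since $s_0(y)\neq0$. Therefore it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
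Both functors descend to the dg quotient $\cQ$ of $\Tw\cE$ by the $K_a$. We claim that both become fully faithful.

Regard twisted complexes as complexes of graded free $R$-modules. The tensor product of an object $C'$ with the Koszul complex of $s_0,\dots,s_n$ is an iterated extension of shifts of the $K_a$. So $C'$ maps to an object whose least index is larger, by a morphism which is invertible in $\cQ$. Given another object $C$, we may iterate to obtain such a morphism $C'\to C''$ in which every index of $C''$ exceeds every index of $C$. Both $\mathsf F$ and $\mathsf G$ are bijective on $\Hom^*_{\Tw\cE}(C,C'')$.

This shows at once that the induced functors are full. For faithfulness, represent a morphism of $\cQ$ by a roof with numerator $C\to C'$. If its image vanishes, then the composite $C\to C''$ already vanishes in the homotopy category of $\Tw\cE$. So the morphism is zero in $\cQ$.

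The powers of $\cL$ split-generate $\Perf(Y)$. Hence $\mathsf G$ identifies the split closure of $\cQ$ with $\Perf(Y)$, and $\mathsf F$ gives the embedding in (1).

If $\Phi$ is unimodular, then $Y$ is smooth by Theorem \ref{thm: smooth}. So $\Perf(Y)=\Coh(Y)$ is homologically smooth, and by (F3) its image is all of $\Fuk(X)$.
\end{proof}

In case (2), it follows in particular that $\Fuk(X)$ does not depend on the sequence of collections used to define it.

\section{Existence of positive degenerations}\label{sec: existence}

We now check that the construction of Gross and Siebert gives degenerations of the kind we have used. Recall that the discrete Legendre transform preserves simplicity \cite[Section 1.5]{GS1}.

\begin{proposition}\label{prop: existence}
Suppose $\Phi$ is simple and its Legendre dual is unimodular. Then, after a dilation, there is a positive toric degeneration of type $(\Phi,H)$. It can be chosen to agree to any given order with the Gross--Siebert smoothing for trivial gluing data.
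\end{proposition}
\begin{proof}
For trivial gluing data, the log structure on $X_0$ is given by slab functions which are sums of monomials with coefficient one \cite[Section 5.1]{GS1}. These are positive on $\Phi$. The smoothing of \cite{GS3} is a toric degeneration with this central fiber. It is projective, embedded by theta functions which lift the $\theta_m$ \cite[Appendix A]{GHS}, and it is defined over $\RR[[\tau]]$; see \cite{Arguz} for the real structure.

Its dual intersection complex is the Legendre dual of $\Phi$. So its generic fiber is smooth by Theorem \ref{thm: smooth}. The local models in the proof of that theorem show that it is toric wherever the slab functions do not vanish.

The family, the smoothness of its generic fiber, and a finite collection of \'etale toric charts covering this locus are all described by finitely many polynomial equations over $\RR[\tau]$. By Artin approximation \cite{Artin}, we may replace the formal solution by a convergent one which agrees with it to any given order. The relative dualizing sheaf is trivial, because it is so on $X_0$ and $H^1(X_0,\cO)=0$.

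It remains to make the charts real and positive at $x\in\Phi$. The monomials of a chart are local equations of Cartier divisors supported on $X_0$. These divisors are invariant under conjugation, so the monomials can be chosen real. After changing signs, their leading coefficients in $\tau$ are positive along one maximal cell containing $x$. On adjacent cells, leading coefficients differ by powers of a slab function and of toric coordinates. So they are positive along every maximal cell containing $x$.
\end{proof}

\begin{corollary}
Let $(\Phi,H)$ be a simple polarized affine manifold which is a rational homology sphere. Assume either that $n=3$, or that $n>3$, $\Phi$ is spin, and both $\Phi$ and its Legendre dual are unimodular. Let $X$ be a smooth fiber of the degeneration of Proposition \ref{prop: existence}. Then
$$\Fuk(X)\cong\Coh(Y),$$
where $Y$ is the smooth generic fiber, over $\Lambda$, of a projective toric degeneration with the Legendre dual data. \qed
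\end{corollary}

\section{Epilogue}\label{sec: epilogue}

We have shown that the Fukaya category of $X$ determines a deformation of the large complex structure limit $\bT(\Phi)$. This deformation is commutative, and in the unimodular case it is a smoothing. These are the two points singled out at the end of \cite{GaSh}. We reached them without compactifying the Weinstein manifold $\mathbf W(\Phi)$ of that article, and we have not shown that $\mathbf W(\Phi)$ is a divisor complement in $X$.

We have also not computed the mirror map. Theorem \ref{thm: main} determines the central fiber, the affine manifold and the local models of $\cY$, but it does not identify $\cY$ with a particular family having these data. One expects it to be the canonical family of \cite{GS3}, whose parameter is known to be a canonical coordinate \cite{RS}. The expansions of Section \ref{sec: A} give charts in which the periods of the two families could be compared.

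Finally, the first part of Theorem \ref{thm: main} makes no assumption on the singularities of $\Phi$. In general $Y$ may be singular, and then the $L_k$ need not generate. It would be interesting to know whether $\Fuk(X)$ is always a crepant categorical resolution of $Y$.

\end{document}
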